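\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\partial}
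\newcommand{\ts}{\otimes}
\newcommand{\bw}{\mathbf w}
\newcommand{\Ire}{I^{\mathrm{re}}}
\newcommand{\Iim}{I^{\mathrm{im}}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\title{DT invariants as root multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dotsenko and Mozgovoy expressed the Donaldson--Thomas invariants of a symmetric quiver as graded dimensions of the Lie algebra of zero modes of a free vertex Lie algebra. We prove that this Lie algebra is the positive half of a Borcherds superalgebra. The proof rests on a Casimir derivation coming from a Poisson bracket on the cohomological Hall algebra, and it continues to work when real simple roots are allowed. In this way we attach Kac polynomials to every symmetrizable generalized Cartan matrix, and prove for them the analogues of Kac's positivity and constant term conjectures and of the Bozec--Schiffmann conjecture. For quivers this gives a proof of these three known theorems that uses no geometry. We also describe the modules formed by the homology of non-commutative Hilbert schemes.
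\end{abstract}

\maketitle

\section{Introduction}

Harvey and Moore \cite{HM} proposed that BPS states should form generalized Kac--Moody algebras in the sense of Borcherds \cite{B}. In their examples the bracket is given by zero modes of vertex operators, and the numbers of BPS states become root multiplicities.
\medskip

The simplest mathematical model for BPS states is the cohomological Hall algebra (CoHA) $\cH_Q$ of a symmetric quiver $Q$, see \cite{KS}. By a theorem of Efimov \cite{E} it is free supercommutative, and its generators are counted by the refined Donaldson--Thomas (DT) invariants $\Omega_\al(q)$. The commutator in $\cH_Q$ therefore only gives an abelian Lie algebra. Dotsenko and Mozgovoy \cite{DM} found a non-abelian one. They identified $\cH_Q^\vee$ with the enveloping vertex algebra of a free vertex Lie algebra $C$, and showed that the DT invariants are the graded dimensions of the Lie algebra of zero modes
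$$\fg_Q=C/\dd C.$$
Its bracket is of the kind considered by Harvey and Moore, but its structure was not determined in \cite{DM}. Although $C$ has one generator for each vertex, $\fg_Q$ usually needs many more. Our first result gives the relations between them.

\begin{theorem}[Theorem \ref{th:DT}]\label{intro:DT}
For every symmetric quiver $Q$ with Euler form $\chi$, the Lie superalgebra $\fg_Q$ is the positive half of a Borcherds superalgebra without real simple roots. More precisely, it is generated by a graded subspace $G=\bigoplus_\beta G_\beta$ subject only to the relations
$$[G_\beta,G_{\beta'}]=0\qquad\text{if }\chi(\al_i,\al_j)\ge0\text{ for all }i\in\supp\beta,\ j\in\supp\beta'.$$
In particular, $\fg_Q$ is free if $\chi(\al_i,\al_j)<0$ for all vertices $i,j$.
\end{theorem}

There is a parallel story for the Kac polynomials, which count absolutely indecomposable representations of a quiver over finite fields. Kac conjectured that their constant terms are root multiplicities of a Kac--Moody algebra and that their coefficients are non-negative. This was proved by Hausel \cite{H} and by Hausel, Letellier and Rodriguez-Villegas \cite{HLV}, respectively. Following Sevenhant and Van den Bergh \cite{SV}, Bozec and Schiffmann \cite{BS} conjectured that all the coefficients are root multiplicities of one graded Borcherds algebra. This was proved by Davison, Hennecart and Schlegel Mejia \cite{DHS}. These proofs use the cohomology of moduli spaces and require a symmetric Cartan matrix. For a symmetrizable matrix one may count representations of species. A constant term theorem then survives, but positivity fails, see \cite{Fei}.
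\medskip

We deduce Theorem \ref{intro:DT} from a more general result, Theorem \ref{th:main}, in which real simple roots are allowed. That result also extends the three theorems above to all symmetrizable types. Let $(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix. For a tuple of partitions $\la=(\la^i)_{i\in I}$ put
$$w(\la)=\sum_i\sum_{a,b\in\la^i}\min(a,b)-\sum_{i<j}\ \sum_{a\in\la^i,\,b\in\la^j}\min(a|c_{ji}|,\,b|c_{ij}|),$$
where $a,b$ run independently over the parts. In the notation of \S\ref{sec:graded}, define $A_\al(q)$ by
\begin{equation}\label{eq:intro}
\sum_\la\frac{q^{-w(\la)}}{(q^{-1})_\la}\,x^{|\la|}=\Exp\Big(\frac{\sum_\al A_\al(q)x^\al}{q-1}\Big).
\end{equation}
For a symmetric matrix this is Hua's formula \cite{Hua} for the Kac polynomials. In finite type, $w$ is the quadratic form of the fermionic formulas of \cite{HKOTY}.

\begin{theorem}[Theorem \ref{th:Kac}]\label{intro:Kac}
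For every symmetrizable generalized Cartan matrix we have $A_\al(q)\in\bN[q]$, and $A_\al(0)$ is the multiplicity of $\al$ in the corresponding Kac--Moody algebra. The series $\sum_\al A_\al(q)x^\al$ is the character of the positive half of an $\bN$-graded Borcherds algebra. This half is the Lie algebra of zero modes of an explicit vertex Lie algebra.
\end{theorem}

Quivers with loops are covered as well (\S\ref{sec:loops}). For quivers, the consequences for Kac polynomials are known and only the proof is different. To our knowledge, Theorem~\ref{intro:DT} and the non-symmetric case of Theorem \ref{intro:Kac} are new. We prove nothing about quivers with potential, and Remark \ref{rm:limit} shows that the naive extension to semistable representations of non-symmetric quivers is false.
\medskip

The main idea is to use a second bracket. The dual of our vertex algebra is a commutative shuffle algebra, and it has a Poisson bracket with simple poles. This gives a cobracket on $C/\dd C$ which fails to be a cocycle by a scalar term, and the scalar is the desired Cartan form. Composing the cobracket with the bracket produces a Casimir derivation, whose eigenvalues restrict the possible relations.
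\medskip

Several ingredients come from earlier work. The last step follows the Casimir arguments of Gabber--Kac \cite[\S9.11]{Kac} and Borcherds \cite{B}. The Poisson bracket is the first order part of a Feigin--Odesskii shuffle commutator. The character computation uses the filtration of Feigin and Stoyanovsky \cite{FS}, which was applied to non-simply laced finite types in \cite{AK}. For quivers, quantized versions of our pole conditions appear in the work of Jindal and Negu\c t \cite{JN}, who use them to describe a CoHA and its BPS Lie algebra. For vertex coproducts on CoHAs see \cite{JKL}.

\subsection*{Structure of the paper}
In \S\ref{sec:conventions} we fix notation and introduce the data from which our algebras are built. In \S\ref{sec:shuffle} we construct the shuffle algebra and the dual vertex algebra, and compute the character of the Lie algebra of zero modes (Proposition \ref{prop:zero}). In \S\ref{sec:casimir} we construct the Casimir derivation (Proposition \ref{prop:casimir}). The main result, Theorem \ref{th:main}, is proved in \S\ref{sec:main}. In \S\ref{sec:app} we apply it to DT invariants, CoHA-modules and Kac polynomials.

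\section{Conventions}\label{sec:conventions}

All vector spaces are complex, and $0\in\bN$. For vertex algebras, vertex Lie algebras and their universal envelopes $\cU(-)$ we refer to \cite[\S4]{DM}.

\subsection{Graded spaces and series}\label{sec:graded}
Let $I$ be a finite or countable set, $L$ the free abelian group with basis $(\al_i)_{i\in I}$, and $L_+$ the monoid generated by this basis. For $\al=\sum_i\al(i)\al_i\in L_+$ we write $|\al|=\sum_i\al(i)$ and $\supp\al=\{i:\al(i)\ne0\}$. We fix a parity homomorphism $p\colon L\to\bZ/2$, and regard $L$-graded spaces as super vector spaces. The Koszul sign rule is always in force, $\tau$ denotes the symmetry of the tensor product, and we usually omit the prefix ``super''. The graded dual of $V$ is denoted by $V^\vee$.

Let $(t)_n=\prod_{r=1}^n(1-t^r)$. For a tuple of partitions $\la=(\la^i)_{i\in I}$, almost all empty, we put
$$|\la|=\sum_i|\la^i|\al_i,\qquad (t)_\la=\prod_{i,a}(t)_{n_{i,a}},$$
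where $n_{i,a}$ is the number of parts of $\la^i$ equal to $a$. Rational functions of $q$ are expanded in powers of $q^{-1}$. The plethystic exponential turns sums into products and satisfies $\Exp(q^kx^\al)=(1-q^kx^\al)^{-1}$.

\subsection{Locality data}

\begin{definition}\label{def:datum}
A \emph{locality datum} consists of $(I,p)$ as above, a decomposition $I=\Ire\sqcup\Iim$ into \emph{real} and \emph{imaginary} vertices with $\Ire$ finite, numbers $m_{ij}\in\bN$ for $i,j\in I$, and a rational symmetric bilinear form $(\cdot,\cdot)$ on $L$, such that:
\begin{enumerate}
\item If $i$ is real, then $\al_i$ is even, $m_{ii}=0$, $d_i:=\frac12(\al_i,\al_i)>0$, and $(\al_i,\al_j)=-d_im_{ij}$ for all $j\ne i$.
\item Unless $i=j\in\Ire$, we have $(\al_i,\al_j)\le0$, with equality if and only if $m_{ij}=0$.
\item If $i,j$ are imaginary, then $m_{ij}=m_{ji}$. If $m_{ii}>0$, then $m_{ii}\equiv p(\al_i)\pmod 2$.
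\end{enumerate}
\end{definition}

We call $i$ and $j$ \emph{adjacent} if $m_{ij}>0$. By (2) this relation is symmetric. A locality datum is fixed until the end of \S\ref{sec:main}.

\subsection{Borcherds algebras}\label{sec:borcherds}
For $i\in\Ire$ let $s_i(\beta)=\beta-d_i^{-1}(\al_i,\beta)\al_i$. Let $G=\bigoplus_{\beta\in L_+\setminus0}G_\beta$ be a graded space with finite-dimensional components such that
\begin{equation}\label{eq:antidominant}
G_\beta\ne0\quad\Longrightarrow\quad(\beta,\al_i)\le0\ \text{ for all }i\in I.
\end{equation}
We denote by $\fn(G)$ the Lie algebra generated by $G$ and by elements $e_i$ of degree $\al_i$, for $i\in\Ire$, subject to the relations
\begin{align}
(\ad e_i)^{1-(\al_i,\beta)/d_i}\,x&=0&&\text{for $x\in G_\beta$, or $x=e_j$, $\beta=\al_j$, $j\ne i$},\label{eq:serre}\\
[x,y]&=0&&\text{for $x\in G_\beta$, $y\in G_{\beta'}$, $(\beta,\beta')=0$}.\label{eq:commute}
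\end{align}
This is the positive half of the Borcherds superalgebra with real simple roots $\al_i$, $i\in\Ire$, and with imaginary simple roots $\beta$ of multiplicities $\dim G_\beta$, see \cite{B,Ray}. For $i\in\Ire$, the space $\bigoplus_{\gamma\ne\al_i}\fn(G)_\gamma$ is an integrable module over the corresponding subalgebra $\fsl_2$. Therefore
\begin{equation}\label{eq:weyl}
\dim\fn(G)_\gamma=\dim\fn(G)_{s_i\gamma},\qquad\gamma\in L_+\setminus\{\al_i\}.
\end{equation}

\section{Shuffle algebras and vertex algebras}\label{sec:shuffle}

\subsection{The shuffle algebra}\label{sec:H}
Let $E$ be the $L$-graded space with one basis vector in each degree $\al_i$, and let
$$\cF=\bigoplus_{n\ge0}\Big(\bC[x_1,\dots,x_n]\big[(x_s-x_t)^{-1}:s\ne t\big]\ts E^{\ts n}\Big)^{\Sigma_n}.$$
We view an element of $\cF_\al$ as a rational function with $\al(i)$ variables of \emph{colour} $i$. It is symmetric in the variables of each even colour and antisymmetric in those of each odd colour. The space $\cF$ is a commutative algebra under the shuffle product
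$$f*g=\sum_{S\sqcup T}\pm f(x_S)\,g(x_T).$$
The sum runs over all distributions of the variables between $f$ and $g$ that respect colours, and $\pm$ is the Koszul sign.

\begin{definition}
Let $\cH\subset\cF$ consist of the functions with the following properties.
\begin{itemize}
\item[(H1)] For variables $x_s,x_t$ of colours $i,j$, the pole along $x_s=x_t$ has order at most $\min(m_{ij},m_{ji})$.
\item[(H2)] Let $i$ be real and let $y$ be a variable of colour $j\ne i$. If any number of variables of colour $i$ are set equal to $x$, then the pole along $x=y$ has order at most $m_{ij}$.
\end{itemize}
\end{definition}

Condition (H2) makes sense because $m_{ii}=0$ for real $i$. Both conditions pass from $f$ and $g$ to each summand of $f*g$, so $\cH$ is a subalgebra. Each $\cH_\al$ is graded by the degree of homogeneity. Its components $\cH_{\al,d}$ are finite-dimensional and vanish for $d\ll0$. We put $\cH_+=\bigoplus_{\al\ne0}\cH_\al$, and call the elements of $\cH_+^2$ \emph{decomposable}.

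The operator $D=\sum_s\dd/\dd x_s$ is a locally nilpotent derivation of $\cH$. Multiplication by a power sum in the variables of one colour is also a derivation of $\cH$. For $\al\ne0$, multiplication by $\bar x=|\al|^{-1}\sum_sx_s$ satisfies $[D,\bar x]=1$ on $\cH_\al$. Hence $D$ is surjective on $\cH_\al$.

Finally, we define
$$\Delta_z\colon\cH\to(\cH\ts\cH)((z^{-1})).$$
For $f\in\cH_{\al+\beta}$, the component of $\Delta_zf$ of degree $(\al,\beta)$ is the expansion of $f(x'+z,x'')$ at $z=\infty$, where $x',x''$ are groups of variables of degrees $\al,\beta$. Denominators involving both groups expand with polynomial coefficients. Conditions (H1) and (H2) within one group are divisibility conditions on the numerator, so they hold for each coefficient of the expansion. Thus $\Delta_z$ is well defined. By the definition of the shuffle product, it is a homomorphism of algebras.

\subsection{The character of the shuffle algebra}
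We write $\la\vdash\al$ if $\la$ is a tuple of partitions with $|\la|=\al$ such that all parts of $\la^i$ equal $1$ for imaginary $i$. The parts of $\la^i$ are called \emph{clusters} of colour $i$. For distinct clusters $c,c'$ of colours $i,j$ and sizes $a,b$, put
$$
B(c,c')=\begin{cases}
2\min(a,b)&\text{if }i=j\in\Ire,\\
1&\text{if $i=j$, $\al_i$ is odd and $m_{ii}=0$},\\
-\min(a\,m_{ji},\,b\,m_{ij})&\text{otherwise}.
\end{cases}
$$
We define $w(\la)=|\al|+\sum_{\{c,c'\}}B(c,c')$, summing over unordered pairs of distinct clusters. If all vertices are real, this is the function $w$ of the introduction, with $|c_{ij}|=m_{ij}$ for $i\ne j$.

\begin{proposition}\label{prop:char}
We have
$$\sum_d\dim\cH_{\al,d}\cdot t^{|\al|+d}=\sum_{\la\vdash\al}\frac{t^{w(\la)}}{(t)_\la}.$$
\end{proposition}

\begin{proof}
Given $\la\vdash\al$, distribute the variables among the clusters of $\la$, and let $\spe_\la$ be the substitution of a single variable $y_c$ for all variables of each cluster $c$. Choose a total order on the tuples $\la\vdash\al$ that refines the componentwise lexicographic order. Let $\cH_{\le\la}\subset\cH_\al$ be the common kernel of the maps $\spe_\mu$ with $\mu>\la$. Since $\spe_\la$ is injective for the smallest $\la$, these spaces form a filtration of $\cH_\al$ with quotients $\spe_\la(\cH_{\le\la})$. So it is enough to prove that
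\begin{equation}\label{eq:gordon}
\spe_\la(\cH_{\le\la})=\Pi_\la\Lambda_\la,\qquad\Pi_\la=\prod_{\{c,c'\}}(y_c-y_{c'})^{B(c,c')},
\end{equation}
where $\Lambda_\la$ is the ring of polynomials in the $y_c$ that are invariant under permutations of clusters of the same colour and size.

Let $f\in\cH_{\le\la}$, and let $c,c'$ be distinct clusters of colours $i,j$ and sizes $a,b$. We claim that $\spe_\la f$ has order at least $B(c,c')$ along $y_c=y_{c'}$. For $i=j\in\Iim$ this follows from (H1) and the (anti)symmetry of $f$. For $i\ne j$, specialize $c$ first. By (H1) or (H2), each of the $b$ variables of $c'$ then contributes a pole of order at most $m_{ij}$. This bounds the pole by $b\,m_{ij}$, and the bound $a\,m_{ji}$ is obtained in the same way.

Now let $i=j\in\Ire$ and $a\ge b$. Specialize all clusters except $c'$, and let $x_t$ be a variable of $c'$. The further substitution $x_t=y_c$ corresponds to replacing the parts $a,b$ by $a+1,1,\dots,1$. This increases $\la$, so the result is zero. Differentiating this identity in $y_c$ and using the symmetry in the $a+1$ variables involved, we see that $\dd f/\dd x_t$ vanishes there too. Hence the partially specialized function is divisible by $\prod_{t\in c'}(x_t-y_c)^2$, and the claim follows. Thus $\spe_\la f/\Pi_\la$ is a polynomial. It lies in $\Lambda_\la$, because $\spe_\la f$ and $\Pi_\la$ have the same symmetry by Definition \ref{def:datum}(3).

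For the opposite inclusion, label the variables of each cluster of size $a$ by \emph{heights} $1,\dots,a$. For distinct variables $x_s,x_t$ of colours $i,j$ and heights $r,r'$, define $\epsilon(s,t)$ according to the three cases in the definition of $B$. In the first case it is $2\delta_{rr'}$, and in the second it is $1$. In the third it is minus the length of
$$\big[(r-1)m_{ji},\,r\,m_{ji}\big]\cap\big[(r'-1)m_{ij},\,r'm_{ij}\big].$$
Then $\sum_{s\in c,\,t\in c'}\epsilon(s,t)=B(c,c')$, so the function $h=\prod_{s<t}(x_s-x_t)^{\epsilon(s,t)}$ satisfies $\spe_\la h=\pm\Pi_\la$. It clearly satisfies (H1). It also satisfies (H2). Indeed, if two of the identified variables have the same height, then $h$ specializes to zero. Otherwise their intervals do not overlap, and they cut out a total length of at most $m_{ij}$ from the interval of $y$.

Let $g$ be a polynomial that is symmetric in the variables of each fixed colour and height. Let $f\in\cH_\al$ be the signed sum of all colour-preserving permutations of $gh$. A summand survives $\spe_\mu$ only if the heights within each cluster of $\mu$ are distinct. In that case the $n$ largest clusters of $\mu^i$ contain at most $n$ variables of each height, hence at most $\la^i_1+\dots+\la^i_n$ variables in total. So $\la^i$ dominates $\mu^i$ for all $i$, and $\mu\le\la$. Therefore $f\in\cH_{\le\la}$.

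For $\mu=\la$ all these bounds are attained, which forces every cluster of size $a$ to have the heights $1,\dots,a$. The surviving permutations are thus exactly those preserving heights, and $\spe_\la f$ is a nonzero scalar multiple of $\Pi_\la\spe_\la g$. Finally, $\spe_\la$ sends power sums in the variables of colour $i$ and height $r$ to power sums over the clusters of colour $i$ and size at least $r$. These generate $\Lambda_\la$, which proves \eqref{eq:gordon}.
\end{proof}

\subsection{The dual vertex algebra}
Let $V=\cH^\vee$, let $\mathbf 1\in V_0$ be dual to the unit, and let $\dd$ be the transpose of $D$. Let $e_i\in V$ be evaluation at $0$ on $\cH_{\al_i}=\bC[x]$. We define $Y(u,z)=\sum_nu(n)z^{-n-1}$ by
$$\langle f,Y(u,z)v\rangle=\langle\Delta_zf,u\ts v\rangle.$$
The next statement extends \cite[\S5]{DM} to our setting.

\begin{proposition}\label{prop:vertex}
The space $V$ is a vertex algebra generated by the elements $e_i$, and $e_i(n)e_j=0$ for $n\ge\min(m_{ij},m_{ji})$. Let $C\subset V$ be the vertex Lie subalgebra generated by the $e_i$. Then
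$$V\cong\cU(C),\qquad C=(\cH_+/\cH_+^2)^\vee.$$
\end{proposition}

\begin{proof}
The series $Y(u,z)$ are fields because the degrees in each $\cH_\al$ are bounded below. The vacuum and translation axioms are immediate. For homogeneous $u,v,v'$, expand $f(x+z,x'+z',x'')$ in $x,x',x''$ and pair the result with $u\ts v\ts v'$. Only finitely many terms contribute. We obtain a rational function of $z,z'$ whose pole along $z=z'$ has order bounded in terms of $u$ and $v$. Its expansions in the regions $|z|>|z'|$ and $|z'|>|z|$ are $\langle f,Y(u,z)Y(v,z')v'\rangle$ and, up to the Koszul sign, $\langle f,Y(v,z')Y(u,z)v'\rangle$. This proves locality.

In the same way, $\langle f,Y(e_{i_1},z_1)\cdots Y(e_{i_n},z_n)\mathbf 1\rangle$ is an expansion of $\pm f(z_1,\dots,z_n)$. It vanishes only for $f=0$, so the $e_i$ generate $V$. The bound on their locality follows from (H1).

As $\Delta_z$ is multiplicative, the coproduct of $V$ dual to $*$ is a homomorphism of vertex algebras. Its space of primitive elements $P(V)=(\cH_+/\cH_+^2)^\vee$ is a vertex Lie subalgebra containing the $e_i$, so $C\subset P(V)$. Recall that $\cU(C)$ is isomorphic, as a graded coalgebra, to the symmetric coalgebra on $C$, see \cite[\S4.3]{DM}. The surjection $\cU(C)\to V$ is a morphism of connected coalgebras that is injective on primitive elements. Hence it is an isomorphism, and $P(V)=C$.
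\end{proof}

\subsection{The Lie algebra of zero modes}\label{sec:zero}
Our main object is the Lie algebra
$$\fg=C/\dd C,\qquad[u,v]=u(0)v.$$
We say that the elements of $(\cH_{\al,d})^\vee$ have \emph{level} $1-|\al|-d$. Then $e_i$ has level $0$, the operator $\dd$ lowers levels by $1$, and the level of $u(n)v$ is $n$ plus the sum of the levels of $u$ and $v$. In particular $\fg=\bigoplus_{\al,k}\fg_\al^k$ is graded by degree and level. We put
$$A_\al(q)=\sum_k\dim\fg^k_\al\cdot q^k.$$

\begin{proposition}\label{prop:zero}
We have $A_\al(q)\in\bN[q]$ and
\begin{equation}\label{eq:hua}
\sum_\al\sum_{\la\vdash\al}(-1)^{p(\al)}\frac{q^{-w(\la)}}{(q^{-1})_\la}x^\al
=\Exp\Big(\frac{\sum_\al(-1)^{p(\al)}A_\al(q)x^\al}{q-1}\Big).
\end{equation}
Moreover:
\begin{enumerate}
\item If $\fg_\al^k\ne0$, then $0\le k\le1-w(\la)$ for some $\la\vdash\al$. The level zero subalgebra is generated by the $e_i$.
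\item If no vertex of $\supp\al$ is adjacent to a vertex of $\supp\beta$, then $[\fg_\al,\fg_\beta]=0$. If $\fg_\al\ne0$, then $\supp\al$ is connected.
\item Let $i$ be real. Then $\fg_{\al_i}=\bC e_i$ and $\fg_{n\al_i}=0$ for $n\ge2$. For every $\beta\in L_+$ we have $\fg_{\beta+n\al_i}=0$ for $n\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\fg$ is spanned by iterated non-negative products of the $e_i$. This gives $k\ge0$ and the description of level zero. The upper bound on $k$ follows from Proposition \ref{prop:char}. This proves (1), and shows that $A_\al$ is a polynomial.

Count an element of level $k$ with the weight $q^{k-1}$. Since $D$ is surjective on $\cH_+$, the map $\dd$ is injective on $C$, so $C_\al$ has the character $A_\al(q)/(q-1)$. Now \eqref{eq:hua} follows from Propositions \ref{prop:char} and \ref{prop:vertex}.

If $i$ and $j$ are not adjacent, then all non-negative products of $e_i$ and $e_j$ vanish. So two mutually non-adjacent sets of vertices generate commuting subalgebras of $C$. This implies (2) and the first part of (3).

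Finally, let $\la\vdash\beta+n\al_i$ have $\ell$ clusters of colour $i$, and let $M=\sum_{j\ne i}\beta(j)m_{ij}$. Then $w(\la)\ge n+\ell(\ell-1)-\ell M-M'$, where $M'$ depends only on $\beta$. This exceeds $1$ for $n\gg0$, uniformly in $\ell$, and we apply (1).
\end{proof}

By Proposition \ref{prop:vertex},
$$\fg^\vee=\{f\in\cH_+:Df\in\cH_+^2\}/\cH_+^2.$$
Every class in $\fg^\vee_\al$ has a translation invariant representative. Indeed, $D$ and $\bar x$ preserve the decomposable elements, so we may replace $f$ by $\sum_{r\ge0}\frac1{r!}(-\bar x)^rD^rf$.

\section{The Casimir derivation}\label{sec:casimir}

\subsection{A Poisson bracket}
The bilinear form of the locality datum has not been used so far. For variables $x_s,x_t$ of colours $i,j$ write $(s,t)=(\al_i,\al_j)$. For $f,g\in\cF$ define
$$\{f,g\}=\sum_{S\sqcup T}\pm f(x_S)\,g(x_T)\,\rho_{S,T},\qquad
\rho_{S,T}=\sum_{s\in S,\,t\in T}\frac{(s,t)}{x_s-x_t}.$$
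The function $\rho_{S,T}$ is antisymmetric, additive in each of $S$ and $T$, and translation invariant. So the bracket is antisymmetric, satisfies the Leibniz rule and the Jacobi identity, and has $D$ as a derivation.

\begin{lemma}\label{lm:poisson}
The subalgebra $\cH\subset\cF$ is closed under the bracket.
\end{lemma}

\begin{proof}
Let $f,g\in\cH$, and let $x_s,x_t$ have colours $i,j$. The summands of $\{f,g\}$ in which $s,t$ lie in the same part satisfy (H1) along $x_s=x_t$. The other summands have at most a simple pole there, and no pole if $(\al_i,\al_j)=0$. By Definition \ref{def:datum}(2) this is allowed, except when $i=j\in\Ire$. In that case $\{f,g\}$ is symmetric in $x_s,x_t$, so it cannot have a simple pole. This proves (H1).

For (H2), let $U$ be a set of variables of a real colour $i$, and let $y$ have colour $j\ne i$. Fix a distribution of all variables outside $U$, and consider the sum of the corresponding summands. By antisymmetry we may assume that $y$ is a variable of $f$. Since $\al_i$ is even, this sum is, up to a sign,
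$$\sum_{P\subset U,\ |P|=r}\varphi(x_P,y)\,\psi(x_{U\setminus P})
\Big(\sum_{s\in P,\,t\in U\setminus P}\frac{2d_i}{x_s-x_t}+\sum_{t\in U\setminus P}\frac{d_im_{ij}}{x_t-y}+\rho'_P\Big).$$
Here $\varphi,\psi$ are $f,g$ with the remaining variables treated as parameters, $r$ is fixed, and $\rho'_P$ is regular at the generic point of the locus where $y$ and all variables of $U$ coincide.

Set all variables of $U$ equal to $x$. Let $\bar\varphi(x,y)$ and $\bar\psi(x)$ be the specializations of $\varphi$ and $\psi$, and let $r'=|U|-r$. In the first inner sum, pair each term with its image under the transposition of $s$ and $t$. The pair is a divided difference, and it specializes to the value of $2d_i(\dd_{x_s}-\dd_{x_t})(\varphi\psi)$. Hence the first two inner sums contribute
$$\binom{|U|}{r}d_i\Big(r'\bar\psi\cdot\Big(\dd_x+\frac{m_{ij}}{x-y}\Big)\bar\varphi-r\,\bar\varphi\,\dd_x\bar\psi\Big).$$
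The pole of $\bar\varphi$ along $x=y$ has order at most $m_{ij}$, and the operator in the inner parentheses annihilates $(x-y)^{-m_{ij}}$. So this expression has a pole of order at most $m_{ij}$. The same is true for the terms with $\rho'_P$.
\end{proof}

\subsection{The cocycle identity}
By the Leibniz rule, the Poisson bracket induces a bracket on $\fg^\vee$. Let
$$\delta\colon\fg\to\fg\ts\fg$$
be its transpose. It is antisymmetric. It preserves degrees and levels, because $\rho_{S,T}$ is homogeneous of degree $-1$. We denote the adjoint action of $\fg$ on $\fg\ts\fg$ by a dot.

\begin{proposition}\label{prop:cocycle}
For $x\in\fg_\al$ and $y\in\fg_\beta$ we have
\begin{equation}\label{eq:cocycle}
\delta[x,y]=x\cdot\delta y-(-1)^{p(\al)p(\beta)}\,y\cdot\delta x+(\al,\beta)\,(1-\tau)(x\ts y).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mu$ be the bracket of $\fg$, and let $\kappa$ act on $\fg_\al\ts\fg_\beta$ by $(\al,\beta)$. The identity reads
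$$\delta\mu=(1-\tau)(\mu\ts1)(1\ts\delta)(1-\tau)+\kappa(1-\tau).$$
By antisymmetry, $(1\ts\mu)(\delta\ts1)=\tau(\mu\ts1)(1\ts\delta)\tau$, so the transposed identity has the same form. The transpose of $\mu$ is the map $\nu$ induced by $\Res_z\Delta_z$. Thus we have to prove that
\begin{equation}\label{eq:dualcocycle}
\nu\{f,g\}=\{f\ts1+1\ts f,\nu g\}+\{\nu f,g\ts1+1\ts g\}+(\al,\beta)(1-\tau)(f\ts g)
\end{equation}
in $(\cH_+/\cH_+^2)^{\ts2}$, for translation invariant $f\in\cH_\al$ and $g\in\cH_\beta$.

In each summand of $\Delta_z\{f,g\}$, the variables of $f$ and $g$ are distributed between the two tensor factors. The terms of $\rho_{S,T}$ whose two variables lie in the same factor add up to $\{\Delta_zf,\Delta_zg\}$, computed in the Poisson algebra $\cH\ts\cH$. By translation invariance, $\Delta_zf=f\ts1+1\ts f+\Delta_z'f$, where $\Delta'_zf$ has coefficients in $\cH_+\ts\cH_+$, and similarly for $g$. Every term of $\{\Delta'_zf,\Delta'_zg\}$ is decomposable in one of the factors. So the residue of $\{\Delta_zf,\Delta_zg\}$ gives the first two terms of \eqref{eq:dualcocycle}.

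The remaining terms of $\rho_{S,T}$ have one variable in each factor. After expansion at $z=\infty$, they multiply the tensor factors of $\Delta_zf$ and $\Delta_zg$ by power sums. So they contribute sums of elements $(f'*g')\ts(f''*g'')$ with $f',f'',g',g''\in\cH$. Such an element vanishes in $(\cH_+/\cH_+^2)^{\ts2}$ unless all variables of $f$ lie in one factor and all variables of $g$ lie in the other. If $f$ lies in the first factor, we obtain
$$\Res_z\ f(x_S+z)\,g(x_T)\sum_{s\in S,\,t\in T}\frac{(s,t)}{z+x_s-x_t}=(\al,\beta)\,f\ts g.$$
If $g$ lies in the first factor, the sign of $z$ is reversed and we obtain $-(\al,\beta)\tau(f\ts g)$.
\end{proof}

\subsection{The action on homology}
Let $R=\mu\delta\colon\fg\to\fg$. We define the \emph{Casimir derivation} by
$$\Theta x=(\al,\al)x-Rx,\qquad x\in\fg_\al.$$

\begin{proposition}\label{prop:casimir}
The map $\Theta$ is a derivation of $\fg$ preserving degrees and levels. It acts on $H_1(\fg)_\gamma$ and on $H_2(\fg)_\gamma$ by the scalar $(\gamma,\gamma)$.
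\end{proposition}

\begin{proof}
Applying $\mu$ to \eqref{eq:cocycle} gives
$$R[x,y]=[Rx,y]+[x,Ry]+2(\al,\beta)[x,y],$$
which says that $\Theta$ is a derivation. The image of $R$ lies in $[\fg,\fg]$, which proves the claim about $H_1$. The boundaries in $\Lambda^2\fg$ are spanned by the elements $x\cdot(a\wedge b)-x\wedge[a,b]$. So, modulo boundaries, the image of \eqref{eq:cocycle} in $\Lambda^2\fg$ is
$$\delta[x,y]\equiv Rx\wedge y+x\wedge Ry+2(\al,\beta)\,x\wedge y=\big((\gamma,\gamma)-\Theta\big)(x\wedge y),\qquad\gamma=\al+\beta.$$
Therefore $(\gamma,\gamma)-\Theta$ sends $2$-cycles of degree $\gamma$ to boundaries.
\end{proof}

\section{Generators and relations}\label{sec:main}

\subsection{Real simple roots}
We shall use the following elementary fact. On an integrable $\fsl_2$-module, an operator of negative weight that commutes with the raising operator is zero. Indeed, it induces highest weight vectors of negative weight in the spaces of linear maps between finite-dimensional submodules.

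For $i\in\Ire$, consider the ideal $\fg^{(i)}=\bigoplus_{\al\ne\al_i}\fg_\al$ and the functional $e_i^*$ with kernel $\fg^{(i)}$ and $e_i^*(e_i)=1$. Define operators on $\fg$ by
$$E_i=\ad e_i,\qquad F_i=-d_i^{-1}(e_i^*\ts1)\delta,\qquad H_i|_{\fg_\beta}=d_i^{-1}(\al_i,\beta).$$

\begin{lemma}\label{lm:sl2}
These operators make $\fg^{(i)}$ an integrable $\fsl_2$-module. For real $j\ne i$, we have $F_ie_j=0$, and $[F_i,E_j]=0$ on $\fg^{(i)}$. Moreover, $[\Theta,F_i]=-2d_iF_i$ on $\fg^{(i)}$.
\end{lemma}

\begin{proof}
The operator $F_i$ lowers degrees by $\al_i$, so it is locally nilpotent. It preserves $\fg^{(i)}$ because $\fg_{2\al_i}=0$. The operator $E_i$ is locally nilpotent by Proposition \ref{prop:zero}(3). We have $\delta e_j=0$ for degree reasons, and $e_i^*$ vanishes on $[\fg,\fg]$. Applying $e_i^*\ts1$ to \eqref{eq:cocycle} with $x=e_j$ and $y\in\fg^{(i)}$, we obtain
$$F_iE_jy=E_jF_iy-\delta_{ij}H_iy.$$
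Finally, $[\Theta,E_i]=2d_iE_i$ and $[\Theta,H_i]=0$. So the operator $[\Theta,F_i]+2d_iF_i$ commutes with $E_i$. It has weight $-2$, hence it is zero.
\end{proof}

\subsection{Imaginary simple roots}
Let $\fk\subset\fg$ be the sum of the components $\fg^0_\al$ with $\supp\al\subset\Ire$. By Proposition \ref{prop:zero}(1), it is the subalgebra generated by the $e_i$ with $i\in\Ire$. The sum $\fm$ of all other components $\fg_\al^k$ is an ideal, and it is stable under $E_i,F_i,H_i$ and $\Theta$.

As $\Theta$ is locally finite, it has a semisimple part $\Theta_s$. This is a derivation which preserves every $\Theta$-stable subspace and satisfies the conclusions of Proposition \ref{prop:casimir}.

\begin{lemma}\label{lm:generators}
There is a subspace $G\subset\fm$, graded by degree and level, such that:
\begin{enumerate}
\item The map $G\oplus\bigoplus_{i\in\Ire}\bC e_i\to\fg/[\fg,\fg]$ is an isomorphism.
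\item We have $F_iG=0$ for all $i\in\Ire$.
\item The derivation $\Theta_s$ acts on $G_\beta$ by $(\beta,\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:sl2}, the operators $E_i,F_i,H_i$ on $\fm$ satisfy the Chevalley relations for the symmetrizable generalized Cartan matrix $\big(d_i^{-1}(\al_i,\al_j)\big)_{i,j\in\Ire}$. They also satisfy the Serre relations. Indeed, for $j\ne i$ the element $e_j\in\fg^{(i)}$ is a lowest weight vector of weight $-m_{ij}$, so $E_i^{m_{ij}+1}e_j=0$. The operator $(\ad F_i)^{m_{ij}+1}F_j$ commutes with $E_i$ and has negative weight, so it vanishes.

Thus $\fm$ is a module over the derived Kac--Moody algebra \cite[Theorem 9.11]{Kac}. The $E_i$ act locally nilpotently, and every vector is killed by all sufficiently long products of the $F_i$. By the complete reducibility theorem \cite[Theorem 10.7]{Kac}, $\fm$ is a direct sum of irreducible lowest weight modules. Hence
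$$\fm_0=\{x\in\fm:F_ix=0\text{ for all }i\in\Ire\}$$
maps onto $\fm/[\fg,\fm]$. The space $\fm_0$ is stable under $\Theta$ by Lemma \ref{lm:sl2}. So we can choose a bigraded $\Theta_s$-stable subspace $G\subset\fm_0$ that maps isomorphically onto $\fm/[\fg,\fm]$. Then (1) and (2) hold, and (3) follows from Proposition \ref{prop:casimir}.
\end{proof}

\begin{lemma}\label{lm:relations}
The space $G$ satisfies \eqref{eq:antidominant}, and the relations \eqref{eq:serre} and \eqref{eq:commute} hold in~$\fg$.
\end{lemma}

\begin{proof}
For real $i$, the elements of $G_\beta$ and the elements $e_j$ with $j\ne i$ are lowest weight vectors in an integrable $\fsl_2$-module. This gives \eqref{eq:serre} and $(\beta,\al_i)\le0$. For imaginary $i$, the last inequality follows from Definition \ref{def:datum}(2).

Let $x\in G_\beta$ and $y\in G_{\beta'}$ be nonzero, with $(\beta,\beta')=0$. By Proposition \ref{prop:zero}(2), both supports are connected, and we may assume that some vertex of $\supp\beta'$ is adjacent to a vertex of $\supp\beta$. By \eqref{eq:antidominant}, we have $(\beta,\al_j)=0$ for all $j\in\supp\beta'$. If such a vertex $j$ is adjacent to $\supp\beta$, then the sum $\sum_i\beta(i)(\al_i,\al_j)$ has a negative term. It must then have a positive term too, so $j$ is real and lies in $\supp\beta$. By connectedness and by symmetry,
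$$\supp\beta=\supp\beta'=:J\subset\Ire.$$
The Cartan matrix of $J$ is indecomposable and annihilates the positive vector $\beta$. So it is of affine type, and our form is positive semidefinite on the span of the $\al_i$ with $i\in J$, see \cite[Chapter 4]{Kac}.

Let $\la\vdash\beta+\beta'$. For a real number $t>0$, let $\gamma_t$ be the sum of $\al_i/d_i$ over all clusters of $\la$ whose colour $i$ and size $a$ satisfy $d_ia>t$. An ordered pair of clusters of colours $i,j$ and sizes $a,b$ contributes
$$\frac{(\al_i,\al_j)}{d_id_j}\min(d_ia,d_jb)$$
to the integral of $(\gamma_t,\gamma_t)$. This equals $B(c,c')$ for distinct clusters $c,c'$, and $2a$ for equal clusters. Hence
$$2w(\la)=\int_0^\infty(\gamma_t,\gamma_t)\,dt\ge0.$$
By Proposition \ref{prop:zero}(1), all levels in $\fg_{\beta+\beta'}$ are at most $1$. But $x$ and $y$ lie in $\fm$ and have real support, so their levels are at least $1$. Therefore $[x,y]=0$.
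\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
For every locality datum, the Lie algebra $\fg=C/\dd C$ is the positive half of a Borcherds superalgebra graded by levels. More precisely, for $G$ as in Lemma \ref{lm:generators}, the natural map $\pi\colon\fn(G)\to\fg$ is an isomorphism.
\end{theorem}

\begin{proof}
Write $\fn=\fn(G)$. The map $\pi$ exists by Lemma \ref{lm:relations}. It induces an isomorphism on $H_1$, so it is surjective and its kernel $K$ lies in $[\fn,\fn]$. We lift $\Theta_s$ to the derivation of $\fn$ that multiplies each generator of degree $\beta$ by $(\beta,\beta)$.

Suppose that $K\ne0$, and choose $\gamma$ with $K_\gamma\ne0$ and $|\gamma|$ minimal. By the five term exact sequence, $K/[\fn,K]$ is a quotient of $H_2(\fg)$, compatibly with $\Theta_s$. By minimality $[\fn,K]_\gamma=0$. So Proposition \ref{prop:casimir} shows that $\Theta_s$ acts on $K_\gamma$ by $(\gamma,\gamma)$. The space $[\fn,\fn]$ is spanned by Lie monomials in at least two homogeneous generators, and these are eigenvectors of $\Theta_s$. Consequently there is a nonzero monomial, in generators of degrees $\beta_1,\dots,\beta_r$ with $r\ge2$ and $\sum_a\beta_a=\gamma$, such that $\sum_a(\beta_a,\beta_a)=(\gamma,\gamma)$. Equivalently,
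\begin{equation}\label{eq:final}
\sum_{a=1}^r(\beta_a,\gamma-\beta_a)=0.
\end{equation}

For real $i$, formula \eqref{eq:weyl} and Lemma \ref{lm:sl2} give $\dim K_{s_i\gamma}=\dim K_\gamma$. By minimality, $(\al_i,\gamma)\le0$. So a generator $e_i$ with $i\in\Ire$ contributes the negative term $(\al_i,\gamma)-2d_i$ to \eqref{eq:final}. A generator from $G$ contributes $\sum_{b\ne a}(\beta_a,\beta_b)$, and every term of this sum is non-positive by \eqref{eq:antidominant}. Hence all generators in our monomial lie in $G$, and their degrees are pairwise orthogonal. By \eqref{eq:commute} the monomial is zero, which is a contradiction.
\end{proof}

\section{DT invariants and Kac polynomials}\label{sec:app}

\subsection{DT invariants}\label{sec:DT}
Let $Q$ be a symmetric quiver with the set of vertices $I$ and the Euler form $\chi$. We use the locality datum
$$\Ire=\varnothing,\qquad p(\al)=\chi(\al,\al)\bmod2,\qquad m_{ij}=-(\al_i,\al_j)=\max(-\chi(\al_i,\al_j),0).$$
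If every vertex has a loop, then $(\cdot,\cdot)$ is the Euler form itself.

The paper \cite{DM} uses the braiding $(-1)^{\chi(\al,\beta)}$. The sign twist recalled in \cite[\S3.2]{DM} identifies that symmetric monoidal category with ours. We apply this twist, which does not affect relations of the form \eqref{eq:commute}. Multiplication by $\prod_{s<t}(x_s-x_t)^{\chi(s,t)}$, where $\chi$ is evaluated on the colours, maps $\cH_Q$ isomorphically onto $\cH$. By \cite[\S5.2, \S5.3]{DM}, it identifies the two products up to signs depending only on degrees, and identifies $V$ with the free vertex algebra of locality $(m_{ij})$. Thus our $\fg$ is $\fg_Q$. Comparing \eqref{eq:hua} with the definition of DT invariants in \cite[\S3.4]{DM} gives
$$q\,\Omega_\al(q)=q^{\ell(\al)}A_\al(q),\qquad\ell(\al)=\sum_i\al(i)\big(1-\tfrac12\chi(\al_i,\al_i)\big).$$

\begin{theorem}\label{th:DT}
The Lie algebra $\fg_Q$ is generated by a bigraded subspace $G$, subject only to the relations $[G_\beta,G_{\beta'}]=0$ for all $\beta,\beta'$ such that $\chi(\al_i,\al_j)\ge0$ whenever $i\in\supp\beta$ and $j\in\supp\beta'$. If $\chi(\al_i,\al_j)<0$ for all $i,j$, then $\fg_Q$ is free, and
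$$\Exp\Big(-\sum_\al(-1)^{\chi(\al,\al)}A_\al(q)x^\al\Big)=1-\sum_\beta(-1)^{\chi(\beta,\beta)}g_\beta(q)x^\beta$$
with $g_\beta(q)=\sum_k\dim G_\beta^k\cdot q^k\in\bN[q]$.
\end{theorem}

\begin{proof}
The condition on $\beta,\beta'$ means that $(\beta,\beta')=0$, so the first claim is Theorem \ref{th:main}. In the free case $U(\fg_Q)$ is the tensor algebra of $G$, and the formula follows from the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

\begin{example}
For the quiver with one vertex and two loops, we obtain
$$\begin{array}{c|ccccc}
\al&1&2&3&4&5\\\hline
A_\al&1&1&q&q+q^3&q+q^2+q^3+q^4+q^6\\
g_\al&1&0&q&q^3&q^2+q^4+q^6
\end{array}$$
\end{example}

\begin{remark}\label{rm:limit}
The theorem does not extend verbatim to semistable representations of a fixed slope. For the Kronecker quiver with three arrows, $\al=(1,1)$ satisfies $\chi(\al,\al)=-1$, and the moduli spaces for $\al$ and $2\al$ are $\mathbb P^2$ and $\mathbb P^5$. Freeness would require a graded embedding of $S^2H_*(\mathbb P^2)$ into a shift of $H_*(\mathbb P^5)$. There is none, since the first space has a component of dimension two.
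\end{remark}

\subsection{CoHA-modules}
We keep the notation of \S\ref{sec:DT}. For $\bw\in\bN^I$, let $e^\bw$ be the product of the powers $x_s^{\bw_i}$ over all variables $x_s$, where $i$ is the colour of $x_s$. By a theorem of Franzen, recalled in \cite[\S3.3]{DM}, the cohomology of the non-commutative Hilbert schemes with framing $\bw$ forms the module
$$\cM_\bw=\cH\Big/\sum_{\al\ne0}\cH*(e^\bw\cH_\al).$$

\begin{corollary}
The space $\cM_\bw^\vee$ is naturally a $\fg_Q$-module. It is a direct sum of shifts of modules $U(\fg_Q)/U(\fg_Q)G'$, where each $G'$ is a sum of some of the spaces $G_\beta$. If $\bw_i>0$ for all $i$, then it is a free $U(\fg_Q)$-module.
\end{corollary}

\begin{proof}
Add an even imaginary vertex $\infty$ with $m_{\infty\infty}=0$ and $m_{i\infty}=-(\al_i,\al_\infty)=\bw_i$. Let $\tilde\fg$ be the Lie algebra of the new datum. Set $x_\infty=0$ and multiply by $e^\bw$. This maps the translation invariant functions of degree $\al+\al_\infty$ bijectively onto $\cH_\al$. It maps the decomposable functions onto the degree $\al$ part of the ideal defining $\cM_\bw$. The operator $\sum_r\frac1{r!}(-x_\infty)^rD^r$ makes a function translation invariant, while preserving decomposability and the restriction to $x_\infty=0$. Hence $\cM_\bw^\vee\cong\bigoplus_\al\tilde\fg_{\al+\al_\infty}$, which is a module over the subalgebra $\fg_Q\subset\tilde\fg$.

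Apply Theorem \ref{th:main} to $\tilde\fg$, and take for $G$ the generators whose degrees do not involve $\al_\infty$. Our module is generated by the generators of degrees $\al+\al_\infty$. The only relations say that such a generator is killed by the spaces $G_\beta$ with $(\beta,\al+\al_\infty)=0$. There are no such $\beta$ if all $\bw_i$ are positive.
\end{proof}

\subsection{Kac polynomials of symmetrizable type}
Let $(c_{ij})_{i,j\in I}$ be a generalized Cartan matrix with a symmetrizer $(d_i)$. We use the locality datum
$$I=\Ire,\qquad(\al_i,\al_j)=d_ic_{ij},\qquad m_{ij}=-c_{ij}\quad(i\ne j).$$
Then \eqref{eq:hua} becomes \eqref{eq:intro}.

\begin{theorem}\label{th:Kac}
The series $A_\al(q)$ defined by \eqref{eq:intro} have the following properties.
\begin{enumerate}
\item They belong to $\bN[q]$, and they are the graded root multiplicities of an $\bN$-graded Borcherds algebra whose real simple roots are the $\al_i$ and whose positive half is $C/\dd C$.
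\item The number $A_\al(0)$ is the multiplicity of $\al$ in the Kac--Moody algebra of $(c_{ij})$.
\item We have $A_{s_i\al}=A_\al$ for $\al\in L_+\setminus\{\al_i\}$. Moreover, $A_\al\ne0$ if and only if $\al$ is a positive root of that Kac--Moody algebra.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Proposition \ref{prop:zero} and Theorem \ref{th:main}. As all vertices are real, $G$ lies in positive levels. So the level zero part of $\fn(G)$ is generated by the $e_i$ subject to the Serre relations, and (2) follows from \cite[Theorem 9.11]{Kac}. The symmetry in (3) follows from Lemma \ref{lm:sl2}. If $A_\al\ne0$, we can use it to reduce $\al$ either to a simple root or to a vector with connected support that pairs non-positively with all $\al_i$. Such a vector is a root by \cite[Theorem 5.4]{Kac}. The converse follows from (2).
\end{proof}

\begin{remark}
The left side of \eqref{eq:intro} has a meaning over finite fields. For adjacent $i<j$, make $S_{ij}=\bF_q[[t]]$ an algebra over $\bF_q[[t_i]]$ and over $\bF_q[[t_j]]$ by $t_i=t^{|c_{ji}|}$ and $t_j=t^{|c_{ij}|}$. Consider tuples of finite $\bF_q[[t_i]]$-modules $M_i$ together with $S_{ij}$-linear maps $S_{ij}\ts M_i\to S_{ij}\ts M_j$. Counting the objects in which $M_i$ has type $\la^i$, with weights $1/|\mathrm{Aut}|$, gives $q^{-w(\la)}/(q^{-1})_\la$.

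Our polynomials differ from those of species. For $c_{12}=-2$ and $c_{21}=-3$ we have $A_{\al_1+\al_2}=1+q$. The species with vertex fields $\bF_{q^2}$, $\bF_{q^3}$ and bimodule $\bF_{q^6}$ has $1-q+q^2$ indecomposable representations of this rank.
\end{remark}

\subsection{Quivers with loops}\label{sec:loops}
Let $Q$ be any finite quiver, and let $(c_{ij})$ be the matrix of its symmetrized Euler form. Following an idea of Mozgovoy \cite{Mo}, we replace a vertex with loops by infinitely many vertices. The real vertices of our datum are the vertices of $Q$ without loops. The imaginary vertices are the pairs $(j,b)$, where $j$ has a loop and $b\ge1$. All vertices are even. The form on $L$ is pulled back from $(c_{ij})$ along the map $L\to\bZ^{Q_0}$ given by $\al_i\mapsto\al_i$ and $\al_{(j,b)}\mapsto b\al_j$. For distinct real vertices $i,i'$ we put
$$m_{ii'}=-c_{ii'},\quad m_{i,(j,b)}=-b\,c_{ij},\quad m_{(j,b),i}=-c_{ij},\quad m_{(j,b),(j',b')}=-c_{jj'}\min(b,b').$$
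The conditions of Definition \ref{def:datum} are satisfied. Under the substitution
$$x^{\al_{(j,b)}}\mapsto q^{\,1-bc_{jj}/2}\,x^{b\al_j},$$
the left side of \eqref{eq:hua} becomes
$$\sum_\la\frac{x^{|\la|}}{(q^{-1})_\la}\prod_{i,j\in Q_0}\ \prod_{a\in\la^i,\,b\in\la^j}q^{-c_{ij}\min(a,b)/2},$$
where $\la$ runs over all $Q_0$-tuples of partitions. By Hua's formula \cite{Hua}, this series equals $\Exp\big(\sum_\al A_{Q,\al}(q)x^\al/(q-1)\big)$, where the $A_{Q,\al}$ are the Kac polynomials of $Q$. The substitution amounts to regrading $\fg$ by $\bN^{Q_0}\times\bN$, with all $e_{(j,b)}$ in positive levels. So Theorem \ref{th:main} has the following consequence, which recovers the theorems of \cite{H,HLV} and the conjecture of \cite{BS} proved in \cite{DHS}.

\begin{corollary}
For every finite quiver $Q$, the Kac polynomials are the graded dimensions of the Lie algebra $C/\dd C$ of the above datum. This Lie algebra is the positive half of an $\bN$-graded Borcherds algebra for the symmetrized Euler form. Its level zero part is the positive half of the Kac--Moody algebra of the full subquiver on the vertices without loops.
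\end{corollary}

\end{document}
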